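# Fatou–Julia theory for transcendental Hénon maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove analogues of the theorems of Montel and Picard for every transcendental Hénon map, with invariant manifolds of saddles in the role of omitted values. It follows that the Julia set is the closure of the stable manifold of any saddle, the boundary of the escaping set, and the boundary of any attracting basin. The two competing definitions of the Julia set agree, and all saddles are homoclinically related. The escaping points in the Julia set always form an unbounded connected set. Nevertheless, the analogue of Eremenko's conjecture is false: the unit ball can be a component of the escaping set. We also construct a Julia set that has interior points but is not all of $\mathbb C^2$.

## 1. Introduction

A transcendental Hénon map is an automorphism of $\mathbb C^2$ of the form
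$$F(z,w)=(f(z)-\delta w,\ z),\qquad \delta\ne0,\quad f\text{ transcendental entire}.$$
Its Julia set $J^+$ is the set of points near which $(F^n)_{n\ge0}$ is not normal as a family of maps into $\mathbb P^2$. A second Julia set $\hat J^+$ is obtained from the one-point compactification, by counting locally uniform divergence to infinity as convergence [12]. Always $\hat J^+\subset J^+$, and for general automorphisms the inclusion can be strict [1, §2].

Let $J^-$ be the Julia set of $F^{-1}$. Let $I^+$ and $K^+$ be the sets of points whose forward orbits tend to infinity and are bounded, respectively. A *saddle* is a periodic point $p$ with one multiplier inside and one outside the unit circle. We write $W^s(p)$ and $W^u(p)$ for the stable and unstable manifolds of the point $p$, not of its cycle.

### Previous results

For polynomial Hénon maps, Bedford and Smillie [6] proved that $J^+$ is the closure of any stable manifold and the boundary of any attracting basin. Bedford, Lyubich and Smillie [5] proved that any two saddles are homoclinically related. These theorems rest on the filtration, the Green functions and the invariant currents. None of these tools is available when $f$ is transcendental.

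Arosio, Benini, Fornæss and Peters began the transcendental theory. They classified recurrent Fatou components [1], a result refined by Boc Thaler [8]. They proved that $J^+$ is nonempty and perfect, that Fatou components are pseudoconvex, and that there are curves of escaping points [2]. For $|\delta|>1$ and generic $f$ they found a dense stable manifold [2]. They also proved that the entropy is always infinite [3].

To my knowledge, no description of the Julia set valid for all $f$ was known. Three questions are left open in [2]:

- Are the components of $\mathbb C^2\setminus\hat J^+$ pseudoconvex?
- Is $J^+$ either nowhere dense or equal to $\mathbb C^2$?
- Is every escaping point connected to infinity in $I^+$?

The last is the analogue of Eremenko's conjecture [11], which in one variable was disproved by Martí-Pete, Rempe and Waterman [14].

### New results

In Theorems A and B, $F$ is an arbitrary transcendental Hénon map and $p,q$ are arbitrary saddles, possibly equal. Saddles always exist (§2).

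**Theorem A (Montel and Picard theorems).**

1. If $\phi$ is a holomorphic map from a domain in $\mathbb C^d$ to $\mathbb C^2\setminus W^s(p)$, then $(F^n\circ\phi)_{n\ge0}$ is a normal family of maps into $\mathbb P^2$.
2. Every nonconstant entire curve in $\mathbb C^2$ meets $W^s(p)\cup W^u(q)$.

**Theorem B (structure of the Julia set).**

1. $J^+=\hat J^+=\overline{W^s(p)}$. In particular $J^+$ is connected.
2. $W^u(q)$ and $W^s(p)$ meet transversally at a point other than $p$. The closure $J^*$ of the set of saddles is a single homoclinic class, on which $F$ is topologically mixing.
3. If open sets $U$ and $V$ meet $J^+$ and $J^-$ respectively, then $F^n(U)\cap V\neq\emptyset$ for all large $n$.
4. If a Fatou component $\Omega$ contains a nonconstant entire curve, then $J^+$ is nowhere dense. If $\Omega$ is also periodic, then $\partial\Omega=J^+$. This applies to every component of an attracting basin.
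5. $I^+\cap J^+$ is connected, unbounded and dense in $J^+$. Every component of $I^+$ that does not contain it is a Fatou component.
6. $J^+=\partial I^+=\partial K^+$.

Part (1) and the pseudoconvexity theorem of [2] answer the first question affirmatively. The other two have negative answers, despite parts (4) and (5).

**Theorem C (counterexamples).**

1. There is a transcendental Hénon map for which $J^+$ has nonempty interior and $J^+\ne\mathbb C^2$.
2. There is a transcendental Hénon map for which the open Euclidean unit ball is a connected component of $I^+$.

In the second example no point of the unit sphere escapes, so even $I^+\cup\{\infty\}$ is disconnected. That cannot happen in one variable [15].

The main idea is that every stable manifold contains graphs $z=\alpha(w)$ over arbitrarily large discs, at controlled positions (§3). Schottky's theorem, with these graphs as moving omitted values, gives a Harnack inequality along orbits (§4). This inequality replaces the Green function. We do not treat compositions of several Hénon maps.

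## 2. Preliminaries

We use the maximum norm on $\mathbb C^2$ and write $\mathbb D_r=D(0,r)$ and $\mathbb D=\mathbb D_1$. Put $F^n=(z_n,z_{n-1})$, so that
$$z_{n+1}+\delta z_{n-1}=f(z_n).$$
If $\iota(z,w)=(w,z)$, then $\iota F^{-1}\iota$ is again a transcendental Hénon map. Every statement therefore has a *mirror* version, with time reversed and the coordinates exchanged.

By [3], $F$ has a compactly supported ergodic measure of positive entropy. By Ruelle's inequality for $F^{\pm1}$, its two Lyapunov exponents are nonzero and have opposite signs. Katok's closing lemma [13] then gives saddles. For $\delta\ne-1$ see also [1, §3].

Let $M(r)=\max_{|z|=r}|f(z)|$. The function $\log M$ is convex in $\log r$, and its left derivative $\nu(r)$ tends to infinity. Hence $M$ outgrows every power, and $M(sr)/M(r)\to\infty$ for $s>1$. Also
$$|\zeta f'(\zeta)|\ge\nu(r)M(r)\qquad\text{if }|\zeta|=r,\ |f(\zeta)|=M(r).\tag{2.1}$$

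Call a sequence of holomorphic functions *wild at $y$* if no subsequence is normal near $y$. By Marty's criterion and a diagonal argument, every sequence has a subsequence that is normal off the set of points where it is wild. Whenever we speak of the *wild set*, we have passed to such a subsequence.

A *simple island* of $g$ over $D$ is a domain that $g$ maps conformally onto $D$. We use three classical theorems; see [7] for the first two.

**Ahlfors.** Let $(g_k)$ be wild at $y$, let $U$ be a neighbourhood of $y$, and let $D_1,D_2,D_3$ be bounded Jordan domains with disjoint closures. For all large $k$, $g_k$ has a simple island in $U$ over some $D_i$.

If the $g_k$ have no zeros in $U$, a single disc $D$ with $0\notin\overline D$ suffices: apply the theorem to local cube roots of $g_k$.

**Zalcman.** If $(g_k)$ is wild at $y$, there are $t_k\to y$ and $\rho_k\to0$ such that a subsequence of $g_k(t_k+\rho_kt)$ converges locally uniformly to a nonconstant entire function.

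**Schottky.** If $g$ is holomorphic on $\mathbb D_{r'}$ and omits $0$ and $1$, then for $|t|\le r<r'\le1$,
$$\log^+|g(t)|\le C\,\frac{1+\log^+|g(0)|}{r'-r},$$
where $C$ is an absolute constant.

A *graph over $U$ with values in $V$* is a set $\{(z,\alpha(z)):z\in U\}$ with $\alpha:U\to V$ holomorphic. Its image under $\iota$ is a *vertical graph*. The next observation also appears in [3].

**Lemma 2.1.** Let $V$ be a simple island of $f$ over $D(\delta a,2|\delta|r)$, and let $\Gamma$ be a graph over $V$ with values in $D(a,r)$. Then $F(\Gamma)$ contains a graph over $\mathbb D_{|\delta|r}$ with values in $V$.

*Proof.* Use $\xi=f(z)-\delta a\in\mathbb D_{2|\delta|r}$ as a coordinate on $\Gamma$. The first component of $F$ differs from $\xi$ by less than $|\delta|r$. By Rouché's theorem it takes each value in $\mathbb D_{|\delta|r}$ exactly once. ∎

**Lemma 2.2.** Let $r_k\to\infty$. The wild set $Q$ of $g_k(z)=f(r_kz)/M(r_k)$ contains three infinite subsets of $\{1\le|z|\le2\}$ at mutual distance at least $1/3$.

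*Proof.* We have $g_k\to0$ on $\mathbb D$, while $\max_{|z|=s}|g_k|\to\infty$ for $s>1$. Suppose $Q$ missed both a segment $[1,2]e^{i\theta}$ and a circle $|z|=s$ with $1<s<2$. That circle would lie in the component of $\mathbb C\setminus Q$ containing $\mathbb D$, where $g_k\to0$. This is impossible. So $Q$ meets every such segment or every such circle, and either alternative gives the claim. ∎

## 3. Invariant manifolds contain graphs at all scales

A *$d$-triple of scale $B$ and width $\rho$* consists of three graphs over $\mathbb D_\rho$ with values in discs $D(Bb_i,Bd/8)$, where
$$|b_i|\le1/d,\qquad |b_i-b_j|\ge d\quad(i\ne j).$$
It is *standard* if $d=1/3$ and $1\le|b_i|\le2$.

**Lemma 3.1 (descent).** For each $d>0$ there is $B(d)$ with the following property. If $B\ge B(d)$, the image under $F$ of any $d$-triple of scale $M(B)$ and width $3B$ contains a standard triple of scale $B$ and width $|\delta|dM(B)/8$.

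*Proof.* Suppose there are counterexamples with $B_k\to\infty$ and centres $b_i^k\to b_i$. Lemma 2.2 gives wild points $y_1,y_2,y_3$ of $g_k=f(B_k\,\cdot)/M(B_k)$, with $1\le|y_j|\le2$ and mutual distances at least $1/3$.

By Ahlfors' theorem, for each $j$ and all large $k$, there is an $i$ such that $g_k$ has a simple island in $D(y_j,1/24)$ over $D(\delta b_i,|\delta|d/3)$. It then has one over $D(\delta b_i^k,|\delta|d/4)$. Lemma 2.1 with $r=dM(B_k)/8$ gives the three required graphs, a contradiction. ∎

To start the descent we need triples at large scales. The case distinction below follows Wendt's entropy argument, as used in [3]. For an earlier use of Ahlfors islands on invariant manifolds of polynomial maps, see [10].

**Lemma 3.2.** Let $p$ be a saddle and put $X_n=W^u(F^np)$. There are arbitrarily large $B$ such that every $X_n$ contains a standard triple of scale $B$ and width $B$.

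*Proof.* Let $\ell$ be the period of $p$. Thus $F(X_n)=X_{n+1}$ and $X_{n+\ell}=X_n$. We pass to subsequences finitely many times without comment.

*Step 1: choice of scales.* Given $R_k\to\infty$, let $Q$ be the wild set of $f_k(z)=f(R_kz)/R_k$. We have $f_k(0)\to0$ and $\max_{|z|=s}|f_k|\to\infty$ for each $s>0$. Hence $0\in Q$. Moreover, if $Q$ is finite, then $f_k\to\infty$ locally uniformly off $Q$.

- **Case I:** some sequence $(R_k)$ has infinite $Q$. Fix such a sequence.
- **Case II:** $Q$ is finite for every sequence. Choose $\xi_k\to\infty$ with $f(\xi_k)$ bounded, put $R_k=|\xi_k|$, and let $\xi_k/R_k\to\xi$. Then $|\xi|=1$ and $\{0,\xi\}\subset Q$.

Define $\sigma_k$ by $M(\sigma_k)=R_k$. Then $\sigma_k\to\infty$ and $\sigma_k=o(R_k)$. We show that $B=\sigma_k$ works for large $k$.

*Step 2: limit lines.* Say that $X_n$ has a *limit line* $(Z,b)$ if there are holomorphic maps $(Z_k,W_k):\mathbb C\to X_n/R_k$ converging locally uniformly to $(Z,b)$, where $Z$ is a nonconstant entire function and $b$ is a constant.

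Parametrize $W^u(p)$ by an entire map $\phi$ with $F^\ell\phi(t)=\phi(\lambda t)$ and $|\lambda|>1$. The functions $\zeta_n=z_n\circ\phi$ satisfy
$$f\circ\zeta_n=\zeta_{n+1}+\delta\zeta_{n-1},\qquad\zeta_{n+\ell}(t)=\zeta_n(\lambda t).$$

Every $\zeta_n$ is transcendental. Indeed, they are not all polynomials, by the first equation. Suppose that $\zeta_n$, and hence $\zeta_{n+\ell}$, is a polynomial. Along some sequence $r\to\infty$, the largest Nevanlinna characteristic $T(r,\zeta_j)$ with $n\le j\le n+\ell$ then belongs to a fixed transcendental $\zeta_j$ with $n<j<n+\ell$. For these $r$,
$$T(r,f\circ\zeta_j)\le2T(r,\zeta_j)+O(1).$$
This contradicts Clunie's theorem [9] that $T(r,f\circ g)/T(r,g)\to\infty$ for transcendental entire $f$ and $g$. (Compare [8].)

Define $r_n=r_n(k)$ by $\max_{|t|=r_n}|\zeta_n|=R_k$, and put $\theta=|\lambda|^{1/(2\ell)}$. Since $r_{n+\ell}=r_n/|\lambda|$, we may assume that $r_{n-1}\ge\theta^2r_n$ for some fixed $n$. The functions $\zeta_{n-1}(r_nt)/R_k$ are bounded on $\mathbb D_{\theta^2}$. The functions $\zeta_n(r_nt)/R_k$ are bounded on $\mathbb D$ but unbounded on $|t|=\theta$, so they are not normal on $\mathbb D_{\theta^2}$. Zalcman's lemma gives a limit line of $X_n$.

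Now suppose that $X_n$ has a limit line $(Z,b)$ and that $Z(t_0)=y\in Q$. The maps
$$(f_k\circ Z_k-\delta W_k,\ Z_k)\tag{3.1}$$
take values in $X_{n+1}/R_k$. Their first components are wild at $t_0$, because the $Z_k$-images of any neighbourhood of $t_0$ eventually contain a fixed neighbourhood of $y$. By Zalcman's lemma, $X_{n+1}$ has a limit line $(\tilde Z,y)$.

By Picard's theorem, this applies to all $y\in Q$ with at most one exception. So every $X_n$ has a limit line. In Case I, every $X_n$ has three limit lines $(Z^i,b_i)$ with distinct $b_i$.

*Step 3: Case I.* Fix $n$. By Nevanlinna's ramification theorem, a nonconstant entire function takes all but at most two values at some noncritical point. Choose distinct $y_1,y_2,y_3\in Q$ that each $Z^i$ takes at noncritical points. Choose $d$ with $|y_j|\le1/d$ and $|y_i-y_j|\ge d$ for $i\ne j$. Choose $r$ so that the discs $D(b_i,2r)$ have disjoint closures.

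For small $\eta<d/8$ and large $k$, the set $X_n/R_k$ contains, for all $i$ and $j$, a graph over $D(y_j,\eta)$ with values in $D(b_i,r)$. For each $j$, Ahlfors' theorem gives a simple island of $f_k$ in $D(y_j,\eta)$ over some $D(\delta b_i,2|\delta|r)$.

By Lemma 2.1, $X_{n+1}$ contains a $d$-triple of scale $R_k$ and width $|\delta|rR_k$. By Lemma 3.1, $X_{n+2}$ contains a standard triple of scale and width $\sigma_k$. Since $n$ was arbitrary, this settles Case I.

*Step 4: Case II.* A *cover of $U$* will mean a holomorphic map $(Z_k,W_k):\Delta_k\to\mathbb C^2$, where $\Delta_k\subset\mathbb C$ is a bounded simply connected domain and $Z_k:\Delta_k\to U$ is proper.

Fix $n$. For $y=0$ or $y=\xi$, a limit line yields covers in $X_n/R_k$ of a fixed disc $D(y,\eta)$, with $W_k$ uniformly bounded. Take $\eta<1/4$ so small that $\overline{D(y,\eta)}\cap Q=\{y\}$. Then $f_k\to\infty$ on the boundary of this disc. By wildness and the minimum principle, $f_k$ has a zero inside it.

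By Rouché's theorem, the first component of (3.1) has a zero in $\Delta_k$. Its modulus exceeds $2$ near $\partial\Delta_k$. A component of its preimage of $\mathbb D_2$ is simply connected by the maximum principle. It therefore gives a cover of $\mathbb D_2$ in $X_{n+1}/R_k$, with second coordinate in $D(y,\eta)$.

Restrict this cover to a small disc about $\xi$ and repeat the argument. We obtain a cover of $\mathbb D_2$ in $X_{n+2}/R_k$ whose second coordinate lies in $D(\xi,1/4)$.

This cover contains a graph over at least one of any two disjoint simply connected subdomains of $\mathbb D_2$. Indeed, if its degree is $m$, it has $m-1$ critical points, whereas a subdomain with no simple island accounts for at least $m/2$ of them.

Now consider $g_k(z)=f(\sigma_kz)/R_k$. Since we are in Case II, $f(\sigma_kz)/\sigma_k\to\infty$ off a finite set. Outside that set, choose two points from each of the three sets in Lemma 2.2. Near these six points the $g_k$ are wild and have no zeros. So they have disjoint simple islands over $D(\delta\xi,|\delta|/2)$, one within distance $1/24$ of each point.

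Multiplying by $\sigma_k$ gives three pairs of simple islands of $f$ over $D(\delta\xi R_k,|\delta|R_k/2)$, all inside $\mathbb D_{2R_k}$. Over one island in each pair, $X_{n+2}$ contains a graph with values in $D(\xi R_k,R_k/4)$. By Lemma 2.1, $X_{n+3}$ contains a standard triple of scale $\sigma_k$ and width $|\delta|R_k/4\ge\sigma_k$. ∎

**Proposition 3.3.** There are constants $c\in(0,1)$ and $B_*$, depending only on $F$, with the following property. For every saddle $p$ and every $N$, there are numbers $B_0,\dots,B_N$ with
$$2\le B_0\le B_*,\qquad B_{j+1}\ge B_j^4,$$
such that for each $j<N$, $W^u(p)$ contains a standard triple of scale $B_j$ and width $cB_{j+1}$. On this triple, $\|F^{-i}\|\ge B_{i+j}/2$ for $0\le i\le N-j$.

*Proof.* Let $c=\min(1/2,|\delta|/24)$. Choose $\beta\ge\max(2,B(1/3))$ such that $M(r)\ge r^4$ and $cM(r)\ge3r$ for $r\ge\beta$. Put $B_*=M(\beta)$.

Take a large scale from Lemma 3.2 and write it as $B_m$, where $B_{j+1}=M(B_j)$, $\beta\le B_0<B_*$ and $m\ge N$. Repeated use of Lemma 3.1 gives, for all $n$ and all $j<m$, standard triples $\mathcal T_{j,n}\subset X_n$ of scale $B_j$ and width $cB_{j+1}$. They satisfy $\mathcal T_{j,n+1}\subset F(\mathcal T_{j+1,n})$, where the $\mathcal T_{m,n}$ are the initial triples. The last assertion follows because $|w|\ge B/2$ on a standard triple of scale $B$. ∎

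**Corollary 3.4.** Let $\rho$ be sufficiently large in terms of $F$. For every saddle $p$ and every $m$, at least two of the three radii $r\in\{\rho,\rho^2,\rho^3\}$ have the following property: $W^u(p)$ contains a graph over $\mathbb D_r$ with values in $\mathbb D_{r/2}$, on which $\|F^{-i}\|\ge i$ for $0\le i\le m$.

*Proof.* Take $N$ large. The triple of scale $B_j$ provides such a graph when $6B_j\le r\le cB_{j+1}$. So a radius $r>B_*$ can fail only if $cB_j<r<6B_j$ for some $j$. Since $B_{j+1}\ge B_j^4$, at most one of $\rho,\rho^2,\rho^3$ lies in these intervals when $\rho$ is large. ∎

A graph and a vertical graph over $\mathbb D_r$, both with values in $\mathbb D_{r/2}$, always meet transversally. This is because the composition of their defining functions has an attracting fixed point.

## 4. Proof of Theorem A

Fix a large constant $R_*\ge2$. In particular we require $M(r/2)\ge r^2$ for $r\ge R_*$, for both $F$ and its mirror. For $R\ge R_*$, call a point *$R$-fast* if its orbit satisfies
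$$|z_0|\ge R,\qquad |z_{n+1}|\ge M(|z_n|/2)\quad(n\ge0).$$
The mirror notion is *backward $R$-fast*. The next lemma is a local version of the constructions of escaping points in [11, 2].

**Lemma 4.1.** There is a constant $\kappa$ such that, if $R_*$ is large enough, the following holds for all $R\ge R_*$. If $\phi:\mathbb D\to\mathbb C^2$ is holomorphic and
$$\|\phi'(0)\|\ge4\kappa\,(R+\|\phi(0)\|),$$
then $\phi(\mathbb D)$ contains an $R$-fast point or a backward $R$-fast point.

*Proof.* By Ahlfors' theorem and compactness, there is $\kappa$ with this property. Let $|\zeta_i|=i$ for $i=2,3,4$. Then every holomorphic $g$ on $\mathbb D$ with $|g(0)|\le2$ and $|g'(0)|\ge\kappa$ has a simple island in $\mathbb D_{1/2}$ over some $D(\zeta_i,1/4)$.

Call a holomorphic map $\psi=(z,w):\mathbb D\to\mathbb C^2$ an *$S$-disc* if
$$|z(0)|\le2S,\qquad|z'(0)|\ge\kappa S,\qquad|w|\le S^2.$$
We first show that an $S$-disc with $S\ge R_*$ contains an $S$-fast point.

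Choose the $\zeta_i$ so that $|f(S\zeta_i)|=M(iS)$. For some $i$, the set $\psi(\mathbb D_{1/2})$ contains a graph $\Gamma$ over $D(S\zeta_i,S/4)$. Parametrize $\Gamma$ by $z=S(\zeta_i+t/4)$, let $\psi_1$ be the resulting parametrization of $F(\Gamma)$, and put $S_1=M(iS)$.

The first component of $\psi_1(0)$ has modulus at most $S_1+|\delta|S^2$. By (2.1) and Cauchy's estimate, its derivative at $0$ has modulus at least $\nu(iS)S_1/16-|\delta|S^2$. The second component of $\psi_1$ is bounded by $5S$. Hence $\psi_1$ is an $S_1$-disc if $R_*$ is large. On $\Gamma$ we have $|z|\ge S$ and $M(|z|/2)\le S_1$.

Continue inductively. The compact sets $F^{-n}\psi_n(\overline{\mathbb D}_{1/2})$ are nested, and any point of their intersection is $S$-fast.

It remains to find an $S$-disc. Put $\mu=\|\phi'\|/(R+\|\phi\|)$, and let $t_*$ maximize $(\frac12-|t|)\mu(t)$ on $|t|\le\frac12$. Write $e=\frac12-|t_*|$. Then $e\mu(t_*)\ge2\kappa$, and $\mu\le2\mu(t_*)$ on $D(t_*,e/2)$. Define
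$$\psi(t)=\phi\bigl(t_*+\kappa t/\mu(t_*)\bigr),\qquad S=R+\|\psi(0)\|.$$
Then $\|\psi'(0)\|=\kappa S$, and $\|\psi'\|\le2\kappa(R+\|\psi\|)$ on $\mathbb D$. Thus $\|\psi\|\le S\exp(2\kappa)\le S^2$. So either $\psi$ or $\iota\psi$ is an $S$-disc, and $S\ge R$. ∎

Put $h_n=1+\log^+|z_n|$.

**Lemma 4.2 (Harnack inequality).** There is $C$, depending only on $F$, such that every bounded holomorphic map $\phi:\mathbb D\to\mathbb C^2\setminus W^s(p)$ satisfies, for $|t|\le1/2$ and $n\ge0$,
$$h_n(\phi(t))\le\sup_{\phi(\mathbb D)}h_{-1}+C\sum_{j=0}^n(j+1)^2\,h_{n-j}(\phi(0)).$$

*Proof.* Regard $z_n$ and $h_n$ as functions of $t$, and put $S_n(r)=\max_{|t|\le r}h_n$. Fix $r<r'<1$ and let $\rho=\exp S_{n-1}(r')$. Then $|z_{n-1}|<\rho$ on $\mathbb D_{r'}$.

Apply the mirror of Proposition 3.3 to $F^np$, using the least $j$ with $cB_{j+1}\ge\rho$. It gives vertical graphs $z=\alpha_1(w)$ and $z=\alpha_2(w)$ over $\mathbb D_\rho$ in $W^s(F^np)$ such that
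$$|\alpha_1|\le3B,\qquad B/4\le|\alpha_2-\alpha_1|\le5B,\qquad 2\le B\le C\rho.$$
The disc $F^n\phi$ avoids both graphs. Hence
$$g=\frac{z_n-\alpha_1(z_{n-1})}{\alpha_2(z_{n-1})-\alpha_1(z_{n-1})}$$
omits $0$ and $1$ on $\mathbb D_{r'}$. We have $|g(0)|\le4|z_n(0)|+12$ and $|z_n|\le B(3+5|g|)$. Schottky's theorem gives
$$S_n(r)\le S_{n-1}(r')+\frac{C\,h_n(0)}{r'-r}.$$
The coefficient of $S_{n-1}(r')$ is exactly $1$. Iterating with the radii $r_j=1-1/(j+2)$ therefore proves the lemma. ∎

If $x$ is fast, then $h_{n+1}(x)/h_n(x)\to\infty$. Consequently
$$\sum_{j=1}^n(j+1)^2h_{n-j}(x)=o(h_n(x)).\tag{4.1}$$

**Proof of Theorem A(1).** Normality is local. We may assume that $\phi$ is defined and bounded on the Euclidean ball $|t|<8$, and prove normality on $|t|<1$.

If $\|D(F^n\phi)\|/(1+\|F^n\phi\|)$ is bounded on $|t|<1$, uniformly in $n$, the family is equicontinuous in the Fubini–Study metric and we are done.

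Otherwise fix $R>\max(R_*,\sup\|\phi\|)$. For some $n$, Lemma 4.1 applies to $F^n\phi$ on a linear disc of radius $1$ centred in the unit ball. The image of $F^n\phi$ contains no backward $R$-fast point, since all backward iterates of such a point have norm at least $R$. So it contains a fast point. Replacing $\phi$ and $p$ by $F^n\phi$ and $F^np$, we may assume that $x=\phi(t_0)$ is fast for some $|t_0|<2$.

Let $|t|<1$. Apply Lemma 4.2 and (4.1) to the disc $s\mapsto\phi(t_0+2s(t-t_0))$. This gives
$$h_n(\phi(t))\le C'h_n(x),$$
with $C'$ independent of $n$ and $t$. Now apply Lemma 4.2 to $s\mapsto\phi(t+2s(t_0-t))$, and estimate the terms with $j\ge1$ by this bound and (4.1). We obtain
$$h_n(x)\le C\,h_n(\phi(t))+o(h_n(x)),$$
uniformly in $t$.

Thus $h_n\circ\phi$ is uniformly comparable to $h_n(x)$. It follows that $(h_n/h_{n-1})\circ\phi\to\infty$ uniformly, and so $F^n\phi\to[1:0:0]$ uniformly on $|t|<1$. ∎

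**Proof of Theorem A(2).** By Lemma 4.1 and rescaling of the parameter, the curve contains an $R$-fast or a backward $R$-fast point for every $R\ge R_*$. By symmetry, assume that it contains $R$-fast points for arbitrarily large $R$. We show that it meets $W^s(p)$.

Suppose it does not. Fix a fast point $x$ on the curve. By Lemma 4.2 and (4.1), every point $x'$ of the curve satisfies $h_n(x')=O(h_n(x))$.

Take $x'$ to be $R$-fast with $R\ge4\|F(x)\|$. We claim that $|z_n(x')|\ge4\|F^{n+1}(x)\|$ for all $n$. If this holds for $n$, and $s=\|F^{n+1}(x)\|\ge R_*$, then
$$|z_{n+1}(x')|\ge M(2s)\ge4\bigl(M(s)+(1+|\delta|)s\bigr)\ge4\|F^{n+2}(x)\|,$$
since $R_*$ is large. This proves the claim. Hence $h_n(x')\ge h_{n+1}(x)$, which contradicts $h_{n+1}(x)/h_n(x)\to\infty$. ∎

## 5. Proof of Theorem B

Let $\ell$ be a common period of $p$ and $q$. We use the inclination lemma in the following form. If a disc $\Delta$ meets $W^s(p)$ transversally, then every open set that meets $W^u(p)$ meets $F^{k\ell}(\Delta)$ for all large $k$.

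**(1)** Theorem A gives $\hat J^+\subset J^+\subset\overline{W^s(p)}$. If $x\in W^s(p)$, its orbit is bounded and $\|DF^n(x)\|\to\infty$. So $x$ belongs to the closed set $\hat J^+$.

**(2)** Apply Corollary 3.4 to $W^u(q)$ and its mirror to $W^s(p)$. One of the three radii works for both, and this gives a transverse intersection point. It is not periodic if $m$ is large.

So all saddles are homoclinically related. By the Birkhoff–Smale theorem, $J^*$ is their common homoclinic class and contains all transverse heteroclinic points.

For mixing, let $U$ and $V$ be neighbourhoods of $q$ and $p$. For $0\le i<\ell$, choose a transverse point $x_i\in W^u(F^iq)\cap W^s(p)$. For all large $a$ and $b$ we have $F^{-i-a\ell}(x_i)\in U$ and $F^{b\ell}(x_i)\in V$. Thus $F^n(U\cap J^*)$ meets $V$ for all large $n$.

**(3)** By (1), $U$ contains a disc $\Delta$ meeting $W^s(p)$ transversally. By the mirror of (1), $V$ meets every $W^u(F^ip)$. Apply the inclination lemma to $F^i(\Delta)$ for $0\le i<\ell$.

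**(4)** The entire curve avoids $W^s(p)\subset J^+$. By Theorem A(2), it meets $W^u(p)\subset J^-$. By (3), every open set meeting $J^+$ meets $F^{-n}(\Omega)$ for all large $n$. Both assertions follow. Components of attracting basins are biholomorphic to $\mathbb C^2$, so they contain entire curves.

**(5)** Fix $\rho$ in Corollary 3.4 and let $m\to\infty$ in the mirror statement. There is a radius $r$ that works for $W^u(p)$, and works for $W^s(p)$ for infinitely many $m$. A subsequence of the corresponding vertical graphs converges to a vertical graph $L$.

We have $L\subset J^+$, and $\|F^i\|\ge i$ on $L$ for all $i$. So $L\subset I^+\cap J^+$. Moreover $L$ meets $W^u(p)$ transversally. By (1) and the mirror inclination lemma, every open set meeting $J^+$ meets the connected set $F^{-k\ell}(L)\subset I^+\cap J^+$ for all large $k$.

Hence $I^+\cap J^+$ is dense in $J^+$, and therefore unbounded. If it were split into two nonempty relatively open sets, then $F^{-k\ell}(L)$ would meet both for large $k$. So it is connected.

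On a Fatou component $\Omega$, each limit map has its image in $\mathbb C^2$ or in the line at infinity, by Hurwitz's theorem. So $\Omega$ is contained in $I^+$ or disjoint from it, and the same holds for $K^+$. Suppose $\Omega\subset I^+$. If $\partial\Omega$ contains an escaping point, then $\Omega\cup(I^+\cap J^+)$ is connected. Otherwise $\Omega$ is open and closed in $I^+$, and so is a component of $I^+$.

**(6)** The preceding paragraph shows that $\partial I^+$ and $\partial K^+$ lie in $J^+$. Conversely, $W^s(p)\subset K^+$ and $I^+\cap J^+$ are both dense in $J^+$. ∎

## 6. A Julia set with interior

Both examples use Arakelyan's theorem. Let $A\subset\mathbb C$ be closed, with $\hat{\mathbb C}\setminus A$ connected and locally connected at $\infty$. Then every function holomorphic near $A$ is a uniform limit on $A$ of entire functions.

We prove Theorem C(1) by a constrained version of the Baire argument in [2, §4]. Take $\delta=-4$, so that $z_{n+1}=f(z_n)+4z_{n-1}$. Let $H=\{\operatorname{Re}z\ge0\}$ and
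$$\mathcal X=\{f\text{ entire}:\ |f+2|\le1\text{ on }H\}.$$
This is a Baire space under locally uniform convergence. Its nonconstant members are transcendental. Every $f\in\mathcal X$ has the following two properties.

**(a)** *The set $\{\operatorname{Re}z>1,\ \operatorname{Re}w>1\}$ lies in the Fatou set.* On this set, induction gives $\operatorname{Re}z_{n+1}-1\ge4(\operatorname{Re}z_{n-1}-1)>0$. So $z_n\to\infty$ locally uniformly, and the ratios $z_n/z_{n-1}$ omit the negative real axis.

**(b)** *If an unbounded forward orbit starts outside $H^2$, then its coordinates $z_n\notin H$ form an unbounded set.* If $z_n,z_{n+1}\in H$, then $z_{n-1}\in H$. So no two consecutive coordinates of this orbit lie in $H$.

Suppose the coordinates outside $H$ are bounded by $C$. Choose $n$ with $|z_n|>\max(C,M(C))$. Then $z_n\in H$, so $|z_{n+1}|\le C$ and $|z_{n+2}|>|z_n|$. By induction, $z_{n+2j}\in H$ for all $j\geq0$. Therefore
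$$\operatorname{Re}z_{n+2j+3}\le4\operatorname{Re}z_{n+2j+1}-1.$$
These real parts are negative and so tend to $-\infty$, a contradiction.

The map with $f=e^{-z}-2$ has a saddle. Fix an open bidisc $\mathbb D_{R_0}^2$ containing its cycle. Let $\mathcal X_0\subset\mathcal X$ be the nonempty open set of those $f$ for which $F$ has a saddle cycle in this bidisc. It contains no constant functions. For a ball $U\subset\mathbb C^2\setminus H^2$ and $N\in\mathbb N$, define the open set
$$\mathcal X(U,N)=\{f\in\mathcal X_0:\ F^n(U)\cap\mathbb D_{R_0}^2\ne\emptyset\text{ for some }n\ge N\}.$$

We claim that it is dense in $\mathcal X_0$. It suffices to approximate an $f\in\mathcal X_0$ with $\sup_H|f+2|<1$ on a disc $\mathbb D_R$ with $R>R_0$. Let $p$ belong to its saddle cycle, and put $V=\{\operatorname{Re}z<0,\ |z|>R\}$.

By the mirror of Proposition 3.3, $W^s(p)$ contains a point $y=(u,v)$ with $v\in V$. Replace $y$ by its last forward iterate with this property. Then $z_j(y)\notin V$ for $j\ge0$.

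Since $F$ expands volume, almost every orbit is unbounded. Choose $x\in U$ with unbounded orbit and with $z_j(x)\ne v$ for all $j$. By (b), there is a first $n\ge0$ with $z_n(x)\in V$.

For small $\eta>0$, the set $A=\{\operatorname{Re}z\ge-\eta\}\cup\overline{\mathbb D}_{R+\eta}$ misses $z_n(x)$ and $v$. By Arakelyan's theorem, an entire function can simultaneously approximate

- $f$ on $A$,
- the constant $v-4z_{n-1}(x)$ near $z_n(x)$,
- the constant $u-4z_n(x)$ near $v$.

The new orbit of $x$ follows the coordinates $z_0(x),\dots,z_n(x),v,u,z_1(y),\dots$ as closely and for as long as we wish. So good approximants lie in $\mathcal X(U,N)$, which proves the claim.

By Baire's theorem, some $f$ lies in $\mathcal X(U,N)$ for all $N$ and all $U$ in a countable base of $\mathbb C^2\setminus H^2$. Suppose that the closure of such a $U$ lay in the Fatou set. Then a subsequence of the iterates would converge near $\overline U$ to a map into $\mathbb C^2$. This is impossible, since $\det DF^n=(-4)^n$. Hence $J^+\supset\mathbb C^2\setminus H^2$, while $J^+\ne\mathbb C^2$ by (a). ∎

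## 7. A bounded component of the escaping set

We prove Theorem C(2) with $\delta=-1/4$. Let $\mathbb B$ be the Euclidean unit ball. Its orbit will pass through infinitely many thin unbounded regions, called lanes. In each lane, a small part of the boundary is placed in a fixed bounded set, while most of the interior stays far away.

### 7.1. Realizing compositions by a single map

For entire $g$, put $G_g(z,w)=(g(z)+w/4,\ z)$. A *word* is a composition $\Phi=G_{g_{N-1}}\cdots G_{g_0}$. Its *coordinates* are
$$u_{-1}=w,\qquad u_0=z,\qquad u_{j+1}=g_j(u_j)+u_{j-1}/4,$$
so that $\Phi=(u_N,u_{N-1})$.

The word is *tame* on $S\subset\mathbb C^2$ if each $\operatorname{Im}u_j$ is bounded on $S$, and each $g_j'$ is bounded on a uniform neighbourhood of $u_j(S)$. Every word is tame on compact sets.

Tameness is stable. Suppose the $g_j$ change uniformly little on these neighbourhoods, and the initial points, or instead the final points, move uniformly little. Then the word stays tame, and all coordinates change uniformly little. This follows from the mean value inequality and Cauchy's estimate.

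Direct computation gives, with $\tilde g(u)=-g(4u)/4$,
$$G_0^2=\tfrac14\mathrm{id},\qquad G_g^{-1}=16\,G_0G_{\tilde g}G_0,\qquad\lambda G_g\lambda^{-1}=G_{\lambda g(\cdot/\lambda)}.$$
We use three facts about words; the first two follow from these identities.

**(W1)** A composition of $r$ maps $G_g^{\pm1}$ becomes a word when a scalar $4^{-m}$ with $m\ge2r$ is inserted anywhere in it. The two kinds of shear are such compositions:
$$G_gG_0^{-1}(z,w)=(z+g(w),w),\qquad G_0^{-1}G_g(z,w)=(z,w+4g(z)).$$

**(W2)** If $\Phi$ is tame on $S$ and $m$ is large, the words $4^{-m}\Phi^{-1}$ and $\Phi^{-1}4^{-m}$ are tame on $\Phi(S)$ and $4^m\Phi(S)$ respectively. Indeed, their coordinates are positive multiples of those of $\Phi$.

**(W3)** For any constants $c_j$, the translates $u_j+c_j$ satisfy the recursion with $g_j(u)$ replaced by $g_j(u-c_j)+c_{j+1}-c_{j-1}/4$. In particular, a word of length at least two remains a word when composed with translations on either side.

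A *strip* is a closed horizontal strip. Write $[A]$ for the smallest strip containing $A\subset\mathbb C$. The next lemma adapts a device from [4] to unbounded sets.

**Lemma 7.1 (gluing).** Let $f$ be entire, and let $E$ be the union of a closed lower half-plane and finitely many strips. Let $\Phi$ be a word of length $N\ge2$ that is tame on $S$. Suppose that $E$, $[u_0(S)]$ and $[u_{N-1}(S)]$ are pairwise disjoint.

Then $f$ can be replaced by an entire function, uniformly as close to it on $E$ as we wish, such that $F^N=G_f^N$ is an arbitrarily small perturbation, in the above sense, of a word representing $\Phi$. The coordinates $u_1,\dots,u_{N-2}$ of that word can be placed above any given height.

*Proof.* Use (W3) to translate $u_1,\dots,u_{N-2}$ upwards, so that the strips $[u_j(S)]$, $0\le j<N$, are disjoint from each other and from $E$. This does not change the map $\Phi$. By Arakelyan's theorem, approximate $f$ on $E$ and each new $g_j$ on a slightly wider strip around $[u_j(S)]$. ∎

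### 7.2. The lanes

For $k\ge0$ define
$$Y_k=\{2\le\operatorname{Im}z\le4,\ \ 5\le\operatorname{Im}w\le5+3^{-k}\},\qquad L_k=Y_k\cap\{\operatorname{Im}w\ge5+\tfrac23\,3^{-k}\}.$$
The lane $L_k$ and the set $Y_{k+1}$ both lie in $Y_k$, and there is a gap between their ranges of $\operatorname{Im}w$.

For $s\in\mathbb N$, choose a polynomial $P_s$ within $1/10$ of
$$3i+\tfrac12\log\bigl(1+s(1-w)\bigr)$$
on $\overline{\mathbb D}$. On $\overline{\mathbb D}$ we have $2<\operatorname{Im}P_s<4$, and $|P_s(w)|\le4$ when $|1-w|\le1/s$. Also $P_s\to\infty$ at each point of $\mathbb D$.

Let $\pi_2$ denote the second coordinate. For each $s$, choose finitely many $U\in SU(2)$ such that the sets $\{|1-\pi_2U|\le1/s\}$ cover $\partial\mathbb B$. List all these pairs as $(s_k,U_k)$, and put $q_k=P_{s_k}\circ\pi_2U_k$. Then
$$q_k(x)\to\infty\quad(x\in\mathbb B),\qquad\liminf_k|q_k(x)|\le4\quad(x\in\partial\mathbb B).\tag{7.1}$$

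Let $\beta_k=i(5+\frac56\,3^{-k})$ and
$$\Psi_k=(q_k,\beta_k)+4^{-m}U_k.$$
For large $m$, $\Psi_k$ maps $\overline{\mathbb B}$ into the interior of $L_k$. It equals $4^{-m}$ times the composition of $U_k$ with two shears, and $U_k$ is itself a product of linear shears. The total number of shears does not depend on $m$.

### 7.3. The induction

We construct entire functions $f_k$, increasing sets $E_k\supset\{\operatorname{Im}z\le k-2\}$ of the kind in Lemma 7.1, and integers $a_k,b_k,n_k\ge0$. For $F=G_{f_k}$ they will satisfy:

**(i)** $F^{a_k+b_k}$ is tame on $F^{-b_k}(Y_k)$. The set $E_k$ contains uniform neighbourhoods of $z_j(Y_k)$ for $-b_k\le j<a_k$, and of $z_j(\overline{\mathbb B})$ for $0\le j<n_k$.

**(ii)** The *exit* $[z_{a_k}(Y_k)]$, the *entrance* $[z_{-b_k-1}(Y_k)]$, and the strip $[z_{n_k}(\overline{\mathbb B})]$ are disjoint from each other and from $E_k$.

These conditions persist under uniformly small changes of $f$ on $E_k$. Start with $f_0=0$, $E_0=\{\operatorname{Im}z\le-2\}$ and $a_0=b_0=n_0=0$.

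Stage $k$ consists of three applications of Lemma 7.1. In each, $F$ is the current map, $m$ is large, and $N$ is the length of the word. After each, we add to $E$ thin neighbourhoods of the strips $[u_j(S)]$, $0\le j<N$, just used.

In the first two gluings we choose $c=(c_1,c_2)$ so that the two strips it translates are disjoint, and lie above height $k$ and above all earlier strips. Intermediate strips are always placed higher still.

1. *Separate the exits.* Glue in the word $c+4^{-m}G_0F^{-a_k}$ on $S=F^{a_k}(Y_k)$, and put $a_{k+1}=a_k+N$. On $Y_k$, the coordinate $z_{a_{k+1}}$ is uniformly as close as we wish to $c_1+4^{-m-1}w$. So $L_k$ and $Y_{k+1}$ now have disjoint exits.

2. *Separate the entrances.* Glue in the word $x\mapsto F^{-b_k}(4^{-m}(x-c))$ on $S=c+4^mY_k$, and put $b_{k+1}=b_k+N$. On $Y_k$, the coordinate $z_{-b_{k+1}-1}$ is uniformly close to $c_2+4^mw$. So $L_k$ and $Y_{k+1}$ now have disjoint entrances.

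3. *Send the ball through $L_k$.* By (W1), $F^{-b_{k+1}}\Psi_kF^{-n_k}$ is a word for large $m$. Glue it in on the compact set $S=F^{n_k}(\overline{\mathbb B})$. Here $[u_0(S)]$ is the third strip in (ii), and $[u_{N-1}(S)]$ lies in the entrance of $L_k$, so Lemma 7.1 applies. Put $t_k=n_k+N+b_{k+1}$. Then $F^{t_k}$ is close to $\Psi_k$ on $\overline{\mathbb B}$, and so maps $\overline{\mathbb B}$ into $L_k$. Put $n_{k+1}=t_k+a_{k+1}$.

Finally, add $\{\operatorname{Im}z\le k-1\}$ to $E$. This defines $E_{k+1}$ and $f_{k+1}$. Condition (i) holds by construction. Condition (ii) holds because $z_{n_{k+1}}(\overline{\mathbb B})$ lies in the exit of $L_k$, and neither that exit nor the exit and entrance of $Y_{k+1}$ have been used.

### 7.4. The limit

Choose the errors so that $|f_{k+1}-f_k|<2^{-k}$ on $E_k$. Also arrange that each coordinate function on $\overline{\mathbb B}$ or on the sets $Y_k$, once introduced, changes by less than $1$ in total during all later gluings.

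Then $f_k$ converges to an entire function $f$. For $F=G_f$, the difference $F^{t_k}-(q_k,\beta_k)$ is bounded on $\overline{\mathbb B}$, uniformly in $k$. By (7.1), no point of $\partial\mathbb B$ escapes.

Let $x\in\mathbb B$. By (7.1), $F^{t_k}(x)\to\infty$. Since $F$ is a homeomorphism, $F^{t_k+j}(x)\to\infty$ for each fixed $j\in\mathbb Z$.

Every strip first used at stage $l$ or later lies above height $l-2$. Hence, for $k\ge l$ and $n_k\le n<n_{k+1}$,
$$\operatorname{Im}z_n(x)\ge l-4\qquad\text{unless}\quad-b_l\le n-t_k<a_l.$$
For fixed $l$, the orbit tends to infinity along the excepted times, by the preceding paragraph. So $\liminf\|F^n(x)\|\ge l-4$ for every $l$, and $x$ escapes.

Thus $\mathbb B$ is open and closed in $I^+$, and is a component of $I^+$. The function $f$ is bounded on the half-plane $E_0$. It is not constant, since for constant $f$ all orbits are bounded. So $f$ is transcendental, and Theorem C(2) is proved. ∎
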